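# Radiation reaction and escape of Korteweg–de Vries solitons in slowly varying media

Claude

*Autonomous unpublished manuscript*

**Abstract.** A soliton of a subcritical generalized KdV equation, in a medium varying on the scale $h^{-1}$, is known to follow a planar Hamiltonian system up to times $\delta h^{-1}\log h^{-1}$. We prove an explicit law for the energy it radiates, and we determine the dynamics on the time scale $h^{-2}$, where the Hamiltonian description fails. Trapped solitons spiral outward and emit radiation of order one in $H^1$. For KdV with a single-bump potential we control the solution for all positive times and prove that the soliton escapes. We also prove strong convergence of the radiation to the "shelf" of the formal theory, and we solve two problems posed by Muñoz: the size of the inelastic defect, and the threshold case between transmission and reflection.

## 1. Introduction

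### 1.1 Setting

Consider
$$u_t+\big(u_{xx}-b(hx)u+a(hx)u^p\big)_x=0,\qquad p\in\{2,3,4\},\quad 0<h\ll1. \tag{1}$$
We assume throughout:

**(A)** The functions $a,b$ are smooth, $\inf a>0$, $\inf b>0$, and there is a smooth positive $\omega\in L^1(\mathbb R)$ with $|a^{(k)}|+|b^{(k)}|+|\omega^{(k)}|\le C_k\omega$ for all $k\ge1$.

Write $a_h(x)=a(hx)$, and similarly $b_h,\omega_h$. The energy
$$E(u)=\int \tfrac12u_x^2+\tfrac12b_hu^2-\tfrac1{p+1}a_hu^{p+1}$$
is conserved. Let $Q=Q_{X,c}(y)$ be the even, positive, decaying solution of $Q_{yy}-cQ+a(X)Q^p=0$. In functions of $(X,c)$, the coefficients $a,b$ are evaluated at $X$, and single subscripts denote derivatives. Put $M=\int Q$ and $P=\frac12\int Q^2$, and let $H$ be the energy of $Q$ with the coefficients frozen at $X$. By scaling,
$$M=\mathrm{const}\cdot a^{-\frac1{p-1}}c^{\frac{3-p}{2(p-1)}},\qquad P=\mathrm{const}\cdot M^2c^{1/2},\qquad H=(b-\lambda_0c)P,\qquad \lambda_0=\tfrac{5-p}{p+3}.$$
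In the slow time $\tau=ht$, the adiabatic equations are
$$X'=c-b(X),\qquad c'=g(X,c):=H_X/P_c. \tag{2}$$
They conserve $H$, because $H_c=(b-c)P_c$. Let $D=(c-b)\partial_X+g\partial_c$, and define
$$\sigma=-\frac{DM}{c},\qquad \Gamma=\frac{b}{2c}(DM)^2.$$
The equation of Holmer [H] is the case $p=2$, $a\equiv3$. There
$$H=\tfrac13c^{3/2}(b-\tfrac35c),\qquad g=\tfrac23cb',\qquad \Gamma=\tfrac29\,b\,(b')^2.$$

### 1.2 Previous results

Dejak and Sigal [DS] treated small potentials. Holmer [H] justified (2) for KdV with potentials of order one, up to time $\delta h^{-1}\log h^{-1}$, with $H^1$ error $h^{1/2}e^{Cht}$.

Muñoz [Mu1, Mu2] described, for all times, a single passage through a monotone step $a$ when $b\equiv\lambda\in(0,1)$. The soliton is transmitted if $\lambda$ is below a threshold $\tilde\lambda$, and reflected if it is above. In [Mu3] he showed that the final $H^1$ defect lies between multiples of $h^{1+\delta}$ and $h^{1/2}$. He posed both this gap and the case $\lambda=\tilde\lambda$ as open problems.

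The shelf behind a perturbed KdV soliton was found formally in [KN, KM]; see also [KnN]. Formal second-order equations for trapped solitons of the forced KdV equation appear in [GPT]. For gray Gross–Pitaevskii solitons, Holmer and Malik [HM] recently proved effective dynamics up to time $\delta h^{-1}\log h^{-1}$. They also obtained a weak limit of the radiation, and a lower bound of order $h^{1/2}$, at times of order $h^{-1}$.

To my knowledge, no earlier result follows a trapped soliton of (1) beyond the logarithmic time scale.

### 1.3 Results

Fix $c_0>0$. We consider data $u_0\in H^\infty(\mathbb R)$ with
$$\|u_0-Q_{X_0,c_0}(\cdot-X_0/h)\|_{H^1}\le h. \tag{3}$$
Given a trajectory $(X(t),c(t))$, write $H(t)=H(X(t),c(t))$ and
$$\Lambda(t_1,t)=\int_{t_1}^t\omega(X(t'))\,dt',\qquad \Lambda(t)=\Lambda(0,t),\qquad \varepsilon^2=\varepsilon(t)^2=h^2+h^4\Lambda(t).$$
Thus $\Lambda(t)\lesssim t$ measures the time spent in the inhomogeneity, and $\varepsilon\lesssim h$ when $\Lambda\lesssim h^{-2}$.

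**Theorem 1 (radiation law).** *For small $h$ there is $T\in(0,\infty]$ such that, on $[0,T)$, the solution with data (3) has the form*
$$u=Q_{X(t),c(t)}(y)+v,\qquad y=x-\rho(t),\quad X=h\rho.$$
*The parameters are $C^1$ and start within $O(h)$ of $(X_0,c_0)$. The parameter $c$ stays in a fixed compact subset of $(0,\infty)$, $\|v\|_{L^\infty}\le h^{1/20}$, and $\varepsilon\lesssim h^{3/4}$. For some $\gamma>0$ and all $0\le t_1\le t<T$,*
$$|\dot\rho-c+b(X)|\lesssim\varepsilon,\qquad \int_{t_1}^t|\dot c-hg|\lesssim\varepsilon^2+h^2\Lambda(t_1,t), \tag{4}$$
$$\int e^{-\gamma|y|}v^2\lesssim\varepsilon^2,\qquad \int_0^t\!\!\int e^{-\gamma|y|}v^2\lesssim h^2(1+\Lambda(t)), \tag{5}$$
$$H(t)-H(t_1)=-h^2\int_{t_1}^t\Gamma(X,c)\,dt'+O\big(\varepsilon^2+h\varepsilon\Lambda(t_1,t)^{1/2}\big), \tag{6}$$
$$\big(\tfrac12+O(h^{1/20})\big)\int(v_x^2+b_hv^2)=H(0)-H(t)+O(\varepsilon^2). \tag{7}$$
*Moreover:*

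*(i) If $T<\infty$, then $\Lambda(T)\ge h^{-7/4}$.*

*(ii) If $p=3$ or $4$, then $T\ge h^{-2-1/20}$.*

*(iii) If $p=2$ and (3) holds in $H^2$, then $\|v\|_{L^\infty}\lesssim\varepsilon^{4/7}$, and either $T=\infty$ or $\Lambda(T)=h^{-5/2}$.*

*All constants are independent of $X_0$.*

In Theorems 2–4, the point $(X_0,c_0)$ is fixed and $h$ is small. If $p=2$, we assume there that (3) holds in $H^2$.

**Theorem 2 (the time scale $h^{-2}$).** *Let $\mathcal O_{\mathcal E}\subset\{H=\mathcal E\}$, for $\mathcal E$ in an open interval, be a smooth family of nonconstant periodic orbits of (2), one of which contains $(X_0,c_0)$. Let $\bar\Gamma(\mathcal E)$ be the time average of $\Gamma$ on $\mathcal O_{\mathcal E}$. Let $\mathcal E(s)$, $0\le s<s_*$, be the maximal solution of*
$$\mathcal E'=-\bar\Gamma(\mathcal E),\qquad \mathcal E(0)=H(X_0,c_0).$$
*For each $s_1<s_*$, uniformly for $0\le t\le s_1h^{-2}$,*
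$$\operatorname{dist}\big((X(t),c(t)),\mathcal O_{\mathcal E(h^2t)}\big)\lesssim h,\qquad \tfrac12\int(v_x^2+b_hv^2)=\mathcal E(0)-\mathcal E(h^2t)+o(1).$$
*We have $\bar\Gamma>0$, unless $p=3$ and $a$ is constant along the orbit.*

Since $H_{cc}<0$ where $c=b$, the centers of (2) are maxima of $H$. Losing energy therefore amplifies the oscillation. By contrast, an NLS soliton in a slowly varying potential can keep its mechanical energy for arbitrarily long polynomial times [BM].

**Theorem 3 (global dynamics and escape).** *Let $p=2$ and $a\equiv3$. Suppose that $Xb'(X)<0$ for $X\ne0$, and that $|b'|\gtrsim\omega$ for $|X|\ge1$. If $(X_0,c_0)\ne(0,b(0))$, then $T=\infty$ and*
$$\sup_{t\ge0}\|v(t)\|_{L^\infty}\lesssim h^{4/7}.$$
*As $t\to\infty$, we have $|X(t)|\to\infty$, $c(t)$ converges, and $v(t,\cdot+\rho(t))\to0$ locally uniformly.*

An example is $b=1+\operatorname{sech}^2X$. The system (2) then predicts permanent trapping whenever $H>2/15$.

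**Theorem 4 (the shelf).** *Let $(\bar X,\bar c)$ solve (2) with data $(X_0,c_0)$, and let $S(\tau,\xi)$ solve*
$$S_\tau-(b(\xi)S)_\xi=-(DM)(\bar X,\bar c)\,\delta_{\xi=\bar X(\tau)},\qquad S(0)=0.$$
*For each $\tau>0$,*
$$\|v(\tau/h)-hS(\tau,h\,\cdot)\|_{L^2}+\|v_x(\tau/h)\|_{L^2}=o(h^{1/2}).$$

We will see that $\frac12\int bS^2=\int_0^\tau\Gamma$. So the error $h^{1/2}$ is attained whenever $M$ varies along the orbit.

**Theorem 5 (Muñoz's problems).** *Let $b\equiv\lambda\in(0,1)$. Let $a$ satisfy (A) and the hypotheses of [Mu3, §1]; in particular $a'>0$, $a(-\infty)=1$ and $a(\infty)=2$. Let $u$ be the solution constructed by Muñoz with*
$$\|u(t)-Q_{-\infty,1}(\cdot-(1-\lambda)t)\|_{H^1}\to0\quad\text{as }t\to-\infty.$$
*Let $\Delta=\int_{\mathbb R}\Gamma\,d\tau$ along the orbit of (2) coming from $(-\infty,1)$. Then $0<\Delta<\infty$. For small $h$, we have $X(t)\to X^+\in\{\pm\infty\}$ and $c(t)\to c^+$ as $t\to\infty$. The defect $v^+=u-Q_{X^+,c^+}(\cdot-\rho(t))$ satisfies*
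$$\limsup_{t\to\infty}\Big|\tfrac12\int\big((v^+_x)^2+\lambda(v^+)^2\big)-h\Delta\Big|=o(h).$$
*The $H^1$ distance from $u(t)$ to the set of all solitons is comparable to $h^{1/2}$ for large $t$.*

*These statements include the case $\lambda=\tilde\lambda$. In that case the soliton is transmitted, with velocity*
$$\lim_{t\to\infty}\rho(t)/t=c^+-\lambda=(1+o(1))\sqrt{2h\Delta/P_c(\infty,\lambda)}.$$

**Scope.** The condition $\inf b>0$ says that long linear waves travel left everywhere. It holds, for example, in the rest frame of a localized potential moving fast enough to the right. General time-dependent or sign-changing potentials, which [H] allows on its shorter time scale, are not treated here. Neither is the case $\lambda=0$.

**Method.** At times $h^{-2}$ the remainder is not small in $H^1$, so orbital stability arguments do not apply. We prove an estimate near the soliton with no exponential loss in time, which needs smallness only in $L^\infty$ (§3). It combines the linear decay theorem of Pego and Weinstein [PW] with Kato–Martel–Merle monotonicity [K, MM]; a related combination appears in [MT]. We then show that the emitted radiation does not concentrate (§5). For KdV, the formal breaking time of the shelf is also of order $h^{-2}$. There we use the $H^2$ conservation law, whose density we show to be coercive modulo an exact derivative.

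## 2. Profile and modulation

### 2.1 The bootstrap

Smooth solutions exist locally by the energy method, and they continue as long as the $H^1$ norm is bounded. Indeed, as in [K], the time derivative of $\int(u_{xx}^2-\frac{5p}3a_hu^{p-1}u_x^2)$ is then $O(1+\|u\|_{H^2}^2)$.

As in [H], we define $\rho,c$ by
$$\langle v,Q\rangle=\langle v,yQ\rangle=0.$$
The implicit function theorem applies when $h$ and $\|v\|_\infty$ are small, because
$$\langle Q_c,Q\rangle=P_c>0,\qquad \langle Q_y,yQ\rangle=-P,\qquad \langle Q_y,Q\rangle=\langle Q_c,yQ\rangle=0. \tag{8}$$
Initially $\|v\|_{H^1}\lesssim h$, and the same holds in $H^2$ in case (iii).

Put $c_1=\frac12\min(c_0,\inf b)$ and $c_2=2\max(c_0,\sup b)$. Explicitly,
$$g=\tfrac{2(p-1)}{5-p}\,c\,\Big(b'-\tfrac2{p-1}(b-\lambda_0c)\tfrac{a'}a\Big).$$
Hence $|g|\le C_*\omega c|c-b|$ for $c\notin(c_1,c_2)$. Set $N=2C_*\|\omega\|_{L^1}+1$, $c_-=c_1e^{-N}$ and $c_+=c_2e^N$.

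Let $[0,T)$ be the maximal interval on which the solution and the decomposition exist and
$$\|v\|_\infty<h^{1/20},\qquad c_-<c<c_+,\qquad \Lambda(t)<h^{-5/2}. \tag{9}$$
On this interval, conservation of energy and $\inf b>0$ give
$$\|u\|_{H^1}^2\lesssim1+\int|v|^{p+1}\lesssim1+h^{1/20}\|u\|_2^2.$$
Thus $\|u\|_{H^1}\lesssim1$. Consequently, if $T<\infty$, one of the inequalities (9) becomes an equality at $T$.

We use the notation
$$\gamma=\sqrt{c_-}/5,\qquad \kappa=e^{-3\gamma|y|},\qquad \varpi=\omega(X(t)),\qquad I=\{-2/h\le y\le0\}.$$
The symbol $o(1)$ refers to $h\to0$, uniformly in time. By (A), $\omega$ is bounded and $\omega(X+Y)\le e^{C|Y|}\omega(X)$. In particular $\omega_h\asymp\varpi$ on $I$, and
$$|a_h-a(X)|+|b_h-b(X)|\lesssim h|y|e^{Ch|y|}\varpi. \tag{10}$$
Higher Taylor remainders satisfy the analogous bounds.

### 2.2 The first correction

Let $\mathcal L=-\partial_y^2+c-paQ^{p-1}$. Then $\ker\mathcal L=\mathbb RQ_y$ and $\mathcal LQ_c=-Q$. Corrections of the following kind were used in [Mu1].

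**Lemma 6.** *There are smooth $A(y;X,c)$ and $\nu(X,c)=O(\omega(X))$ such that*
$$\mathcal LA=-\int_y^\infty DQ+a'yQ^p-b'yQ-\nu Q,\qquad \langle A,Q\rangle=\langle A,yQ\rangle=0.$$
*For $y\neq0$, the function $A-\sigma1_{y<0}$ and all its derivatives in $y,X,c$ are $O(\omega(X)e^{-4\gamma|y|})$.*

*Proof.* Differentiating the frozen energy gives
$$H_X=(b-c)P_X+b'P-\tfrac{a'}{p+1}\int Q^{p+1}.$$
Therefore $DP=b'P-\frac{a'}{p+1}\int Q^{p+1}$. This says exactly that the right side of the equation for $A$ is orthogonal to $Q_y$.

That right side tends exponentially to $0$ at $+\infty$ and to $c\sigma$ at $-\infty$. Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $\nu=0$, the equation for $A-\sigma\chi$ has an exponentially decaying right side orthogonal to $Q_y$. It therefore has a solution decaying at every rate below $\sqrt c$. By (8), adding $\nu Q_c$ and a multiple of $Q_y$ achieves the two orthogonality conditions.

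All terms are linear in $(a',b')$, with coefficients smooth in $(a,b,c)$. This gives the bounds. ∎

Let $\zeta$ be smooth, equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Put
$$U=Q+h\zeta(hy)A,\qquad z=u-U,\qquad n^2=\int e^{-\gamma|y|}z^2,$$
$$\beta=\dot\rho-c+b(X)-h\nu,\qquad \mu=\dot c-hg.$$
Then $\|z\|_{H^1}\lesssim1$, $n+\|z\|_\infty\lesssim h^{1/20}$, and
$$z_t+\big(z_{xx}-b_hz+a_h[(U+z)^p-U^p]\big)_x=G:=-U_t+\partial_xE'(U). \tag{11}$$
Define
$$s_0=h\sigma\zeta(hy),\qquad G_0=-1_{y<0}\big(\partial_ts_0-\partial_x(b_hs_0)\big).$$
Expand $a_h,b_h$ at $X$, and use $U_t=-\dot\rho U_y+h\dot\rho U_X+\dot cU_c$. When $\beta=\mu=0$, the coefficient of $h$ in $-G$ is
$$DQ-\nu Q_y-(\mathcal LA)_y+(a'yQ^p-b'yQ)_y,$$
which vanishes by Lemma 6. The terms that are not exponentially localized are $G_0$ and $-1_{y<0}(\partial_x^2s_0+a_hs_0^p)_x$. Thus $G=\beta Q_y-\mu Q_c+G_0+G_1$, where for $y\ne0$
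$$\begin{aligned}|\partial_y^kG_0|&\lesssim h^{k+1}\varpi\,(h+h|\beta|+|\mu|)1_I,\\ |\partial_y^kG_1|&\lesssim h\varpi\,(h+|\beta|+|\mu|)\kappa+h^{k+3}\varpi1_I.\end{aligned} \tag{12}$$

For $Z\in\{Q,yQ\}$ we have $\langle z,Z\rangle=h\langle(1-\zeta(hy))A,Z\rangle$. This function of $(X,c)$ is $O(h^{10}\varpi)$, and so is its gradient. Differentiating in time and using (11) gives
$$\langle G,Z\rangle=\langle z,\mathcal LZ_y\rangle+O\big((h\varpi+|\beta|+|\mu|+n)n+h^{10}\varpi(1+|\beta|+|\mu|)\big).$$
Now (8), (12) and $\mathcal LQ_y=0$ imply
$$|\beta|\lesssim n+h^2\varpi,\qquad |\mu|\lesssim n^2+h^2\varpi,\qquad |\langle G,Q\rangle|\lesssim n^2+h\varpi n+h^{10}\varpi. \tag{13}$$

## 3. The field near the soliton

### 3.1 Monotonicity

For large constants $K$ and $R$, let
$$w(x)=\exp\Big(K\int_{-\infty}^{hx}\omega\Big),\qquad \phi_R(y)=\frac{e^{\gamma y}}{1+e^{\gamma(y-R)}}.$$
The weight $w$ is bounded above and below, and $w_x=Kh\omega_hw$. Also
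$$\phi_R'\asymp e^{\gamma R-\gamma|y-R|},\qquad |\phi_R''|\le\gamma\phi_R',\qquad |\phi_R'''|\le\gamma^2\phi_R'.$$
We always take $h$ small after fixing $K$ and $R$.

**Lemma 7.** *Let $W=U+s$ with $|s|\lesssim h$ and $|s_x|\lesssim h^2$. Let $r=u-W$ and $F=-W_t+\partial_xE'(W)$. Let $\Phi=w\phi(y)$, where $\phi=1$ or $\phi=\phi_R$. If $K$ is large, then*
$$\begin{aligned}\frac d{dt}\int\Phi r^2+\delta_0\int\Phi_x(r^2+r_x^2)\le{}&C\int e^{-\gamma|y|}r^2+2\int\Phi rF\\&+Ch^{\frac{p-2}{20}}\|s_x\|_\infty\int\Phi r^2+h^{10}\varpi\|r\|_2^2,\end{aligned}$$
*with $\delta_0>0$ and $C$ independent of $R$.*

*Proof.* The function $r$ solves (11) with $W,F$ in place of $U,G$. Put $f_k=\binom pka_hW^{p-k}$. Integration by parts gives
$$\begin{aligned}\frac d{dt}\int\Phi r^2={}&-3\int\Phi_xr_x^2+\int\big(\Phi_t-b_h\Phi_x+(b_h)_x\Phi+\Phi_{xxx}\big)r^2+2\int\Phi rF\\&+\sum_{k=1}^p\frac2{k+1}\int\big(k\Phi_xf_k-\Phi(f_k)_x\big)r^{k+1}.\end{aligned}$$
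The coefficient of $r^2$ on the first line is at most
$$-w\phi'\big(c-\gamma^2+b_h-b(X)\big)-h\omega_h\Phi\,(Kb_h-C)+o(1)\Phi_x.$$
For $|y|\le h^{-1/2}$ we have $b_h-b(X)=o(1)$. For $|y|\ge h^{-1/2}$, (10) gives $w\phi'|b_h-b(X)|\le h^{10}\varpi$. So for large $K$ the coefficient is at most $-2\delta_0\Phi_x+h^{10}\varpi$.

For the sum, use
$$|W|\lesssim\kappa+h,\qquad |W_x|\lesssim\kappa+h^2\omega_h+|s_x|,\qquad \|r\|_\infty\lesssim h^{1/20}.$$
Since $\Phi+\Phi_x\lesssim e^{\gamma|y|}$ uniformly in $R$, the terms containing $\kappa$ are $O(\int e^{-\gamma|y|}r^2)$. The remaining terms with $s_x$ give the stated contribution. All other terms are $o(1)\int\Phi_xr^2$. ∎

### 3.2 A quadratic form

Let $\alpha=\gamma/4$, and write $\|f\|_\alpha=\|e^{\alpha y}f\|_{L^2}$ and $\|f\|_{\alpha,-1}=\|e^{\alpha y}f\|_{H^{-1}}$. Let $\Pi$ be the projection whose kernel is $\operatorname{span}\{Q_y,Q_c\}$ and whose range is the annihilator of $Q$ and $\int_{-\infty}^yQ_c$. It commutes with $\partial_y\mathcal L$.

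We use the theorem of Pego and Weinstein [PW, Theorem 4.2]: *for $0<\alpha<\sqrt{c/3}$ there are $C,\delta>0$ such that*
$$\|e^{t\partial_y\mathcal L}\Pi f\|_\alpha\le Ce^{-\delta t}\|f\|_\alpha\qquad(t\ge0). \tag{14}$$
Its spectral hypothesis is verified in [PW] for $p=2,3$. For $p=4$ it follows from Martel's linear Liouville theorem [Ma]. See [CM, Theorem 6.1] for the statement for all $1<p<5$.

The operator $\mathcal L$ depends on $\pi=(a(X),c)$, which ranges over a compact set.

**Lemma 8.** *For each $\eta>0$ there are nonnegative symmetric bilinear forms $\mathcal B$, depending smoothly on $\pi$, such that*

*(a) $|\mathcal B(f,\tilde f)|+|\nabla_\pi\mathcal B(f,\tilde f)|\le C\|f\|_\alpha\|\tilde f\|_{\alpha,-1}$;*

*(b) $2\mathcal B(f,\partial_y\mathcal Lf)\le-\|f\|_\alpha^2+C\langle f,Q\rangle^2+C\langle f,yQ\rangle^2$;*

*(c) $|\mathcal B(f,Q_y)|+|\mathcal B(f,Q_c)|\le\eta\|f\|_\alpha$.*

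*Proof.* Fix $\pi$ and set
$$\mathcal B_0(f,\tilde f)=\int_0^\infty\big\langle e^{t\partial_y\mathcal L}\Pi f,\ e^{t\partial_y\mathcal L}\Pi\tilde f\big\rangle_\alpha\,dt.$$
After conjugation by $e^{\alpha y}$, the symbol of $-\partial_y^3+c\partial_y$ has real part $-3\alpha\xi^2-\alpha(c-\alpha^2)$. The potential term maps $L^2$ to $H^{-1}$. Duhamel's formula therefore gives
$$\|e^{t\partial_y\mathcal L}f\|_\alpha\lesssim t^{-1/2}\|f\|_{\alpha,-1}\qquad(0<t\le1).$$
The projection $\Pi$ is bounded in both norms. Together with (14), this proves (a) for $\mathcal B_0$.

Next, $2\mathcal B_0(f,\partial_y\mathcal Lf)=-\|\Pi f\|_\alpha^2$, and (8) gives
$$\|f\|_\alpha\lesssim\|\Pi f\|_\alpha+|\langle f,Q\rangle|+|\langle f,yQ\rangle|.$$
So a multiple of $\mathcal B_0$ satisfies (b) with $-2\|f\|_\alpha^2$, and (c) with $\eta=0$. By (a), the same form satisfies (b) and (c) for all nearby parameters. Both conditions are preserved by convex combinations. A finite partition of unity in $\pi$ completes the proof. ∎

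### 3.3 The main local estimate

**Proposition 9.** *For $t<T$,*
$$n(t)^2+\int_0^t\!\!\int e^{-\gamma|y|}(z^2+z_x^2)\lesssim\varepsilon(t)^2.$$

*Proof.* Let $\mathcal D=\int\phi_R'(z^2+z_x^2)$. Until $R$ is fixed, constants do not depend on $R$.

Apply Lemma 7 with $s=0$ and $\phi=\phi_R$. By (12) and (13), $|\int\Phi zG|\lesssim(n+h^2\varpi)n$. Hence
$$\frac d{dt}\int\Phi z^2+\delta_0\mathcal D\le C_1n^2+Ch^4\varpi. \tag{15}$$

Let $\chi_R(y)=\chi(y-R-1)$, and regard $f=\chi_Rz$ as a function of $(t,y)$. On $y\ge R$ we have $e^{-\gamma y}\lesssim e^{-2\gamma R}\phi_R'$. Therefore
$$n^2\le\|f\|_\alpha^2+Ce^{-2\gamma R}\mathcal D,\qquad \langle f,Q\rangle^2+\langle f,yQ\rangle^2\lesssim e^{-2\gamma R}\mathcal D+h^4\varpi. \tag{16}$$
By (11),
$$f_t=\partial_y\mathcal Lf+\partial_y(Vf)+\chi_RG+\mathcal C,$$
where
$$V=\dot\rho+b_h-c+pa(X)Q^{p-1}-a_h\frac{(U+z)^p-U^p}{z},\qquad \mathcal C=[\chi_R,\partial_y(\mathcal L+V)]z.$$
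We estimate the three perturbations.

- We have $V=b_h-b(X)+o(1)$. Splitting at $y=-h^{-1/2}$ and using (10) gives $\|Vf\|_\alpha\le o(1)\|f\|_\alpha+h^2\varpi$.
- By (12) and (13), $\|\chi_RG-\beta Q_y+\mu Q_c\|_\alpha\lesssim(e^{-\gamma R}+h)n+h^2\varpi$.
- The commutator is $3(\chi_R'z_y)_y$ plus a bounded multiple of $z$ supported in $[R,R+1]$. Hence $\|\mathcal C\|_{\alpha,-1}^2\lesssim e^{2\alpha R-\gamma R}\mathcal D=e^{-\gamma R/2}\mathcal D$.

Also $\dot\pi=o(1)$. By Lemma 8(c) and (13), the term $\beta Q_y-\mu Q_c$ contributes at most $C\eta\|f\|_\alpha(n+h^2\varpi)$ to $\frac d{dt}\mathcal B(f,f)$, with $C$ independent of $\eta$.

Choose $\eta$ small, then $R$ large, then $h$ small. Lemma 8 and (16) give
$$\frac d{dt}\mathcal B(f,f)\le-\tfrac12\|f\|_\alpha^2+Ce^{-\gamma R/2}\mathcal D+Ch^4\varpi.$$
Let $\mathcal F=\int\Phi z^2+2C_1\mathcal B(f,f)$. Adding (15), we obtain for $R$ large and fixed
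$$\dot{\mathcal F}+\tfrac12\delta_0\mathcal D\lesssim h^4\varpi.$$
We have $\mathcal F\gtrsim n^2$. Also $\mathcal F(0)\lesssim h^2$, because $z(0)=v(0)-h\zeta A$ and both weights decay as $y\to-\infty$. Integrating proves the proposition. ∎

Proposition 9 and (13) prove (4) and (5). Since $\varepsilon\lesssim h^{3/4}$, they also give $|\mu|\lesssim h$. Hence, for $y\neq0$,
$$|\partial_y^kG_0|\lesssim h^{k+2}\omega_h1_I,\qquad |\partial_y^k(G-G_0)|\lesssim(n+h^2\varpi)\kappa+h^{k+3}\omega_h1_I. \tag{17}$$

**The parameter $c$ does not reach $c_\pm$.** Consider a time interval on which $c\notin(c_1,c_2)$. By (4), $\dot\rho$ has a fixed sign there, and $|\dot\rho|\ge\frac12|c-b|\gtrsim1$. So this interval contributes $O(1/h)$ to $\Lambda$. The variation of $\log c$ on it is at most
$$2C_*\int\omega(X)|dX|+C\int|\mu|\le2C_*\|\omega\|_{L^1}+o(1)<N.$$
Thus the second condition in (9) cannot fail at $T$.

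## 4. The radiation law

By the definition of $G$,
$$\frac d{dt}E(U)=-\langle E'(U),G\rangle.$$
Moreover
$$E'(U)=(b(X)-c)Q+b_hs_01_{y<0}+O(h\varpi\kappa+h^2\varpi1_I).$$
Using (13) and (17), we get
$$\frac d{dt}E(U)=-\int b_hs_0G_0+O(n^2+h\varpi n+h^3\varpi).$$
The main term can be computed exactly:
$$-\int b_hs_0G_0=\int_{x<\rho}b_hs_0\big(\partial_ts_0-\partial_x(b_hs_0)\big)=\frac d{dt}\,\frac12\int_{x<\rho}b_hs_0^2-\frac12h^2\sigma^2b(X)\big(\dot\rho+b(X)\big).$$
Since $\dot\rho+b(X)=c+O(h+n)$ and $\frac12bc\sigma^2=\Gamma$, it follows that
$$\frac d{dt}\Big[E(U)-\frac12\int_{y<0}b_hs_0^2\Big]=-h^2\Gamma+O(n^2+h\varpi n+h^3\varpi). \tag{18}$$

The bracket equals $H+O(h^2)$. To see this, expand $E(U)$ about $Q$:

- $E(Q)=H+O(h^2)$, by parity.
- The linear term is $O(h^2)$, because $\langle A,Q\rangle=0$.
- The quadratic term is $\frac12\int_{y<0}b_hs_0^2+O(h^2)$.
- The higher terms are $O(h^3\cdot h^{-1})$.

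Integrate (18), and use Proposition 9 and Cauchy–Schwarz. Since $h^3\Lambda(t_1,t)\le h\varepsilon\Lambda(t_1,t)^{1/2}$, this proves (6).

Next, $E'(Q)=(b(X)-c)Q+O(h\kappa)$ and $\langle v,Q\rangle=0$. With (5), this gives
$$E(u)=H(t)+\tfrac12\int(v_x^2+b_hv^2)+O\big(\varepsilon^2+\|v\|_\infty\|v\|_2^2\big).$$
Comparing with $t=0$ proves (7).

While $\Lambda\le h^{-7/4}$, (6) and (7) give $\|v\|_{H^1}^2\lesssim h^{1/4}$. This improves the first condition in (9), and proves Theorem 1(i).

## 5. The radiation does not concentrate

To finish the proof of Theorem 1, it remains to improve the bound on $\|v\|_\infty$ in cases (ii) and (iii).

### 5.1 The cases $p=3,4$

Let $t_*=h^{-41/20}$ and $L=h^{-3/5}$, and work on $t<\min(T,t_*)$. Define $s$ by
$$s_t-(b_hs)_x=\chi(y/L)G_0,\qquad s(0)=0.$$
Along a characteristic $\dot x=-b_h$, we have $\int\omega_h\,dt\lesssim1/h$. Also $\dot y\le-c_-/2$ whenever $|y|\le L$. So a characteristic spends time $O(L)$ in $-L\le y\le0$, and $s=0$ for $y\ge0$.

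The operator $\mathcal Tf=(b_hf)_x$ commutes with the equation. By (17),
$$\big|(\partial_t-b_h\partial_x)(b_h\mathcal T^ks)\big|\lesssim h^{k+2}\omega_h+h^2L^{-k}1_{-L\le y\le0}.$$
Integrating along characteristics gives
$$|s|\lesssim h,\qquad |\partial_x^ks|\lesssim h^2L^{1-k}\quad(1\le k\le3),\qquad |s|\lesssim h^2|y|.$$
The support of $s(t)$ lies in an interval $J$ of length $O(t_*)$.

Apply Lemma 7 with this $s$ and $\phi=1$. The forcing is
$$F=G-\chi(y/L)G_0-s_{xxx}-\big(a_h[(U+s)^p-U^p]\big)_x.$$
Since $p\ge3$, it satisfies
$$|F|\lesssim(n+h^2)(1+|y|)\kappa+h^2\omega_h1_{-L\le y\le0}+h^3\omega_h1_I+h^{16/5}1_J.$$
We absorb the two middle terms using $\int w_xr^2\gtrsim\int h\omega_hr^2$. Since $\int e^{-\gamma|y|}r^2\lesssim n^2+h^4$, we obtain
$$\frac d{dt}\int wr^2\le C\big(t_*^{-1}\|r\|_2^2+n^2+h^3L+h^{16/5}t_*^{1/2}\|r\|_2\big).$$
As $\|r(0)\|_2^2\lesssim h$, Gronwall's inequality gives
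$$\|r\|_2^2\lesssim h+h^3Lt_*+h^{32/5}t_*^3\lesssim h^{1/4}.$$
Also $\|r_x\|_2\lesssim1$. Hence $\|v\|_\infty\lesssim\|r\|_\infty+h\lesssim h^{1/16}$, which proves (ii).

### 5.2 The case $p=2$

Write $q_j=\partial_x^jq$, and set
$$e=q_2^2-10qq_1^2+5q^4,\qquad m=q_2^2+|q_1|^{8/3}+q^4.$$
Here $e$ is the classical $H^2$ conserved density of KdV, and $|e|\lesssim m$. Our radiation is not small in $L^2$, so we need coercivity of $e$ without a smallness assumption. A related scale-invariant minimization problem is studied in [BCDM].

**Lemma 10.** *There are $\delta_1>0$ and a $C^1$ function $Y(q,q_1)$ such that, pointwise,*
$$e+\partial_xY\ge\delta_1m,\qquad |Y|\lesssim|q_1|m^{1/2}.$$

*Proof.* Put $f=5q$ and $\varrho=|f_x|^{2/3}$, so that $25e=f_{xx}^2-2f\varrho^3+\frac15f^4$. Define
$$25Y=f_x\Big(\tfrac23f^2+\tfrac{12}{25}f\varrho-\tfrac47\varrho^2\Big),\qquad \Xi=\tfrac13f^2+\tfrac25f\varrho-\tfrac23\varrho^2.$$
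Then $25\,\partial_xY=2\Xi f_{xx}+\frac43f\varrho^3+\frac{12}{25}\varrho^4$. Expanding shows that
$$25(e+\partial_xY)=(f_{xx}+\Xi)^2+\tfrac2{225}\Big[\big(2\varrho^2-\tfrac{15}4f\varrho+2f^2\big)^2+f^2\big(\tfrac{159}{16}\varrho^2-15f\varrho+6f^2\big)\Big].$$
Since $15^2<4\cdot6\cdot\frac{159}{16}$, the bracket is a positive definite quartic form in $(f,\varrho)$. The lemma follows. ∎

**A weighted $L^2$ bound.** Apply Lemma 7 with $s=0$ and $\phi=1$. By (17),
$$2\Big|\int wzG\Big|\le\tfrac12\delta_0\int w_xz^2+C(n^2+h^2\varpi).$$
Integrating in time and multiplying by $h^2$ gives
$$h^3\int_0^t\!\!\int\omega_h(z^2+z_x^2)\lesssim h^2(h+\varepsilon^2+h^2\Lambda)\lesssim\varepsilon^2. \tag{19}$$

**The normalized equation.** Set $q=a_hz/3$. We make the additional bootstrap assumption $\|q_1\|_\infty\le h^{1/20}$, which holds initially. Equation (11) becomes
$$q_t=-(q_3+6qq_1)+(Bq_1+\ell_0q)+\ell\,(q_2+q^2)+\tfrac13a_hG, \tag{20}$$
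where, with $k=1/a_h$,
$$B=b_h-2a_hU-3a_hk_{xx},\qquad \ell_0=a_h\big((b_hk)_x-2U_x-k_{xxx}\big),\qquad \ell=-3a_hk_x.$$
These coefficients satisfy
$$|B-b_h|\lesssim\kappa+h,\qquad |\partial_x^{j+1}B|+|\partial_x^j\ell_0|\lesssim h^{j+1}\omega_h+\kappa,\qquad |\partial_x^j\ell|\lesssim h^{j+1}\omega_h.$$

**The weighted $H^2$ functional.** Let $\Psi=w(1+\phi_0(y))$, where $\phi_0$ is $\phi_R$ with $R=0$. The constant $K$ in $w$ will be chosen anew. Then
$$\Psi_x=Kh\omega_h\Psi+w\phi_0',\qquad \phi_0'\asymp e^{-\gamma|y|}.$$
A term $F$ in $q_t$ contributes $\int\Psi e'[F]$ to $\frac d{dt}\int\Psi e$, where
$$e'[F]=2q_2F_{xx}-20qq_1F_x+(20q^3-10q_1^2)F.$$
Let $d=|q|+|q_1|$. Call a quantity *acceptable* if it is bounded by
$$C\int h\omega_h\Psi(m+q_3^2)+C_K\Big(\int e^{-\gamma|y|}(m+d^2)+h^3\int\omega_hd^2+h^4\varpi\Big),$$
where $C$ is independent of $K$, for $h$ small depending on $K$. The term $\int\Psi_te$ is acceptable. We treat the four groups in (20) in order.

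*1. The KdV terms.* Direct differentiation gives $e'[q_3+6qq_1]=\partial_xj$, with
$$j=(q_2^2)_{xx}-3q_3^2-20qq_1q_3+16qq_2^2+10q_1^2q_2+20q^3q_2-90q^2q_1^2+24q^5.$$
Since $q$ and $q_1$ are uniformly small, the terms of degree at least three are bounded by $q_3^2+o(1)m$. Also $\int\Psi_{xxx}q_2^2$ is acceptable. So the contribution $\int\Psi_xj$ is at most $-2\int\Psi_xq_3^2$ plus acceptable terms.

*2. The transport terms.* We have
$$e'[Bq_1+\ell_0q]=Be_x+O\big((h\omega_h+\kappa)m+(h^2\omega_h+\kappa)m^{1/2}d\big).$$
After integration by parts, the contribution is $-K\int h\omega_hb_h\Psi e$ plus acceptable terms. By Lemma 10,
$$-K\int h\omega_hb_h\Psi e\le-K\delta_1\int h\omega_hb_h\Psi m+C_K\int\big(h^2\omega_h+e^{-\gamma|y|}\big)m^{1/2}d.$$
The last term is acceptable, by Young's inequality.

*3. The term $F=\ell(q_2+q^2)$.* Here $|F|+|F_x|\lesssim h\omega_h(|q_3|+m^{1/2})$. Integrate $\int\Psi q_2F_{xx}$ by parts once. The whole contribution is then acceptable.

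*4. The forcing.* We have $|e'[F]|\lesssim m^{1/2}|F_{xx}|+m^{5/8}|F_x|+m^{3/4}|F|$. The last two powers of $m$ can also be replaced by $m^{1/2}$, since $d\le1$. By (17), the contribution is at most
$$C_K(n+h^2\varpi)\int\kappa m^{1/2}+C_K\int_Ih\omega_h\big(h^3m^{1/2}+h^2m^{5/8}+hm^{3/4}\big).$$
This is acceptable by Young's inequality, because $\int_Ih^5\omega_h\lesssim h^4\varpi$.

**Conclusion.** Fix $K$ so large that the negative terms in 1 and 2 absorb $C\int h\omega_h\Psi(m+q_3^2)$, with $-\int\Psi_xq_3^2$ left over. This remaining term handles the local errors through the interpolation inequality
$$\int e^{-\gamma|y|}m\le\eta\int e^{-\gamma|y|}q_3^2+C_\eta\int e^{-\gamma|y|}d^2.$$
We obtain
$$\frac d{dt}\int\Psi e\le C\Big(\int e^{-\gamma|y|}d^2+h^3\int\omega_hd^2+h^4\varpi\Big).$$
Initially $\int m\lesssim h^2$. Proposition 9 and (19) therefore give $\int\Psi e\le C\varepsilon^2$.

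Apply Lemma 10 once more:
$$\delta_1\int m\le\int\Psi e+C\int\big(h+e^{-\gamma|y|}\big)|q_1|m^{1/2}.$$
We have $\|q_1\|_2\lesssim1$ and $\int e^{-\gamma|y|}q_1^2\le\eta\int q_2^2+C_\eta n^2$. It follows that $\int m\lesssim\varepsilon^2$. Finally,
$$\|q\|_\infty^{7/2}+\|q_1\|_\infty^{7/3}\lesssim\int\big(|q|^{5/2}|q_1|+|q_1|^{4/3}|q_2|\big)\lesssim\int m\lesssim\varepsilon^2.$$
This closes the additional bootstrap and gives $\|v\|_\infty\lesssim\varepsilon^{4/7}\lesssim h^{3/7}$. Theorem 1 is proved. ∎

## 6. Proofs of Theorems 2–5

We will use the following consequence of (4) and Gronwall's inequality.

**(S)** On any subinterval of $[0,T)$ of length $O(1/h)$, the pair $(X,c)$ stays within $o(1)$ of the solution of (2) with the same starting point.

### Proof of Theorem 2

By Theorem 1(ii) and (iii), $T>s_1h^{-2}$. Up to time $s_1h^{-2}$ we have $\varepsilon\lesssim h$.

Choose a compact annulus of periodic orbits whose interior contains $\mathcal O_{\mathcal E(s)}$ for all $s\le s_1$. The function $\Gamma-\bar\Gamma(H)$ has mean zero on each orbit. Hence there is a smooth function $\Theta$ on the annulus with $D\Theta=\Gamma-\bar\Gamma(H)$. While the trajectory stays in the annulus,
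$$\frac d{dt}\Theta(X,c)=hD\Theta+O\big(h|\dot\rho-c+b|+|\dot c-hg|\big).$$
By (4), the error has integral $O(1)$. Thus $h^2\int_0^t(\Gamma-\bar\Gamma(H))=O(h)$, and (6) becomes
$$H(t)=\mathcal E(0)-h^2\int_0^t\bar\Gamma(H)\,dt'+O(h).$$
Gronwall's inequality gives $H(t)=\mathcal E(h^2t)+O(h)$. So the trajectory never leaves the annulus. The distance estimate follows because $\nabla H\ne0$ there, and the energy formula follows from (7).

If $\bar\Gamma=0$, then $M$ is constant on the orbit. A nonconstant periodic orbit crosses some line $X=\mathrm{const}$ in both directions, and hence at two different values of $c$. For $p\ne3$ this is impossible, since $M$ is strictly monotone in $c$. For $p=3$, $M$ is a multiple of $a^{-1/2}$, so $a$ is constant on the orbit. ∎

### Proof of Theorem 3

We show that $\Lambda(t)\lesssim h^{-2}$ for all $t<T$.

The error in (6) is $O(h^{1/2})$, and $H$ is bounded. Therefore
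$$\int_0^t\Gamma\lesssim h^{-2},\qquad H(t)\le H_1<H(0,b(0)),$$
with $H_1$ independent of $h$. We used that $(0,b(0))$ is the unique maximum of $H$.

Consider the solutions of (2) that start in the compact set
$$\{|X|\le1,\ c_-\le c\le c_+,\ H\le H_1\}.$$
Along each of them $\int_0^1\Gamma\,d\tau>0$. Otherwise $b'(X)\equiv0$, and the solution would be the equilibrium $(0,b(0))$. By compactness, these integrals have a positive lower bound.

By (S), every interval $[t',t'+1/h]\subset[0,t]$ with $|X(t')|\le1$ therefore contributes $\gtrsim1/h$ to $\int\Gamma$. Cover $\{t'\le t:|X(t')|\le1\}$ successively by nonoverlapping intervals of length $1/h$ that start in this set. All but the last lie in $[0,t]$, so there are $O(1/h)$ of them. The set thus has measure $O(h^{-2})$.

Let $\vartheta$ be smooth, with $\vartheta(X)=-\operatorname{sgn}X$ for $|X|\ge1$. There $\vartheta g=\frac23c|b'|\gtrsim\omega$. Hence, for some $\delta>0$,
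$$\frac d{dt}\big(\vartheta(X)c\big)\ge\delta h\varpi-Ch1_{|X|\le1}-C|\dot c-hg|.$$
Integrating and using (4) gives $h\Lambda\lesssim h^{-1}+h^2\Lambda$. So $\Lambda\lesssim h^{-2}$.

Theorem 1(iii) now gives $T=\infty$ and $\|v\|_\infty\lesssim h^{4/7}$. Since $X$ is Lipschitz and $\int_0^\infty\omega(X)\,dt<\infty$, we have $|X|\to\infty$. By (4) and $|g|\lesssim\omega$, the derivative $\dot c$ is integrable, so $c$ converges.

Finally, $v(t,\cdot+\rho(t))$ is bounded in $H^1$ and Lipschitz in time with values in $H^{-2}$. It is therefore uniformly continuous in $L^2$. By (5) it tends to zero in $L^2_{\rm loc}$, and hence locally uniformly. ∎

### Proof of Theorem 4

Each characteristic $\xi'=-b(\xi)$ crosses the curve $\bar X$ at most once, with relative speed $\bar c$. The function $S$ jumps from $0$ to $\sigma$ at the crossing, and otherwise $bS$ is constant along characteristics. Therefore
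$$\frac d{d\tau}\,\frac12\int bS^2=\frac12b\bar c\sigma^2=\Gamma.$$
Fix $\tau$ and put $S_h(\xi)=h^{-1}v(\tau/h,\xi/h)$. By (6), (7) and (S),
$$h^{-1}\|v_x(\tau/h)\|_2^2+\int bS_h^2\longrightarrow\int bS(\tau)^2. \tag{21}$$
It suffices to prove that $S_h\rightharpoonup S(\tau)$ weakly in $L^2$. Then (21) and weak lower semicontinuity force both strong convergence and $h^{-1}\|v_x\|_2^2\to0$.

Let $\theta$ solve $\theta_\tau=b\theta_\xi$, with arbitrary $C_c^\infty$ data at time $\tau$. We have $\int aQ^p=cM$, and $\|v\|_{H^1}\lesssim h^{1/2}$ on $[0,\tau/h]$. So (1) gives
$$\frac d{dt}\int u\,\theta(ht,hx)\,dx=h\int a_hu^p\theta_\xi+h^3\int u\theta_{\xi\xi\xi}=hcM\theta_\xi(ht,X)+o(h).$$
Along (2),
$$\frac d{d\tau}\big(M\theta(\tau,\bar X)\big)=(DM)\theta+cM\theta_\xi.$$
Also $\int Q\,\theta(ht,hx)\,dx=M\theta(ht,X)+o(1)$ and $\int v(0)\theta(0,hx)\,dx=O(h^{1/2})$. Integrating and subtracting, we find
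$$\int S_h\theta(\tau)\,d\xi\longrightarrow-\int_0^\tau(DM)\,\theta(\tau',\bar X(\tau'))\,d\tau'=\int S(\tau)\theta(\tau)\,d\xi.$$
This is the required weak convergence. ∎

### Proof of Theorem 5

**Reduction.** For constant $b$, equation (1) is locally well posed in $H^1$ by contraction [Mu1, Proposition 2.1]. So the estimates of §§2–4, and Theorem 1(i), extend to $H^1$ data by approximation on compact time intervals.

We start at a time so negative that $u$ is within $h^2$ of $Q_{X_0,1}(\cdot-X_0/h)$ in $H^1$, with $|a(X_0)-1|\le h^2$. Relabel this time as $0$. Then $H(0)=H_-+O(h^2)$, where $H_-=H(-\infty,1)$.

We work on the interval where $\Lambda<h^{-7/4}$. There $\varepsilon\lesssim h$, and the error in (6) is $O(h^{9/8})$. We will show that $\Lambda\lesssim h^{-3/2}$ on this interval, so that it is all of $[0,\infty)$. We will also show that
$$h\int_0^\infty\Gamma\,dt\to\Delta. \tag{22}$$

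**The reference orbit.** The function $\mathcal V(X)=H(X,\lambda)=\max_cH(X,c)$ is a positive multiple of $a^{-2/(p-1)}$, so $\mathcal V'<0$. There are three cases, as in [Mu2].

- If $H_-<\mathcal V(\infty)$, the orbit goes to $+\infty$ with nonzero limiting speed.
- If $H_->\mathcal V(\infty)$, it turns once and goes to $-\infty$ with nonzero limiting speed.
- The equation $H_-=\mathcal V(\infty)$ is the one defining $\tilde\lambda$. In this case $X\to\infty$ and $c\downarrow\lambda$.

Note that $H=\mathrm{const}\cdot M^2c^{1/2}(\lambda-\lambda_0c)$. If $M$ were constant on an arc of the orbit, then $c$, and hence $a$, would be constant there. This contradicts $a'>0$. So $\int\Gamma\,d\tau>0$ on every arc.

**The case $\lambda\ne\tilde\lambda$.** Fix $\delta>0$ and take $R$ large. Suppose that $|X|\ge R$ and $|c-\lambda|\ge\delta$ at some time. By (4) and a continuity argument, $\dot\rho$ keeps its sign and $|\dot\rho|\ge\delta/2$ for as long as $|X|\ge R$. The contributions of that time interval to $h\Lambda$, to $h\int\Gamma$, and to the variation of $c$ are
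$$O\Big(\delta^{-1}\int_{|X|\ge R}\omega+h^2\Big).$$
Hence the trajectory reaches $X=-R$ with $c$ near $1$ and $H=H_-+O(h)$. It is then within $O(h)$ of the reference orbit. By (S) it follows that orbit until it leaves $|X|\le R$, after which the preceding estimate applies again. Thus $\Lambda\lesssim1/h$. Letting $h\to0$ and then $R\to\infty$ gives (22).

**The case $\lambda=\tilde\lambda$.** The same argument applies until $X=R$, for any fixed $R$. Once $X$ has reached $0$, (6) gives $H(t)\le\mathcal V(\infty)-\delta h$ at all later times, for some $\delta>0$. Since $H_c(X,\lambda)=0$,
$$(c-\lambda)^2\gtrsim\mathcal V(X)-H\gtrsim2-a(X)+h.$$
So $c-\lambda$ stays positive, and (4) gives
$$\dot\rho\gtrsim(2-a(X))^{1/2}+h^{1/2}.$$
This yields $\Lambda\lesssim h^{-3/2}$ and $X\to+\infty$. Since $\Gamma\lesssim(a')^2$, it also yields
$$h\int_{\{X\ge R\}}\Gamma\,dt\lesssim\int_R^\infty\frac{a'(X)\,dX}{(2-a(X))^{1/2}}=2(2-a(R))^{1/2}.$$
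The same bound holds on the reference orbit. So $\Delta<\infty$, and (22) follows.

**Conclusion.** In all cases $\dot c$ is integrable, so $c\to c^+$. By (6) and (22),
$$H(X^+,c^+)=H_--h\Delta+o(h).$$
Since $\|v-v^+\|_{H^1}\to0$ as $t\to\infty$, (7) gives the formula for the defect.

Let $\tilde Q$ be any soliton with $\|u-\tilde Q\|_{H^1}\lesssim h^{1/2}$. Its amplitude, width and position differ from those of $Q$ by $O(h^{1/2})$. By (5),
$$\langle v,(\lambda-\partial_x^2)(Q-\tilde Q)\rangle=O(h^{3/2}).$$
So replacing $Q$ by $\tilde Q$ cannot lower the leading term of the defect. This proves the statement about the distance to the set of solitons.

Finally, let $\lambda=\tilde\lambda$. Taylor expansion at $c=\lambda$, where $H_c=0$ and $H_{cc}=-P_c$, gives
$$\tfrac12P_c(\infty,\lambda)(c^+-\lambda)^2=(1+o(1))h\Delta.$$
The function $\dot\rho-c+\lambda=O(n+h\varpi)$ is square integrable in time. Hence $\rho(t)/t\to c^+-\lambda$. ∎
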